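\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[The maximum of the six-vertex height function]{Nesting of level loops and the maximum of the six-vertex height function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximum of the height function of the six-vertex model with weights $a=b=1$ and $1\le c\le 2$, a range which includes square ice. With zero boundary values, we show that the maximum stays within a bounded distance of its mean, with exponential tails that are uniform over all simply connected domains. In a domain of size $N$, the mean is asymptotic to $\sqrt{2/(\pi\arcsin(c/2))}\,\ln N$. Both results come from a decomposition along nested level loops. A weight $s$ per loop separating a point from the boundary turns the exponential moments of the height into a generating function which is nearly multiplicative over scales. We determine its growth exponent for every $s\ge1$ from the recently established convergence to the Gaussian free field. The concentration of the maximum follows from a recursion on the nesting tree, and does not use the scaling limit.
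\end{abstract}

\maketitle

\section{Introduction}

The six-vertex model began as a model of ice, and its entropy was computed by Lieb \cite{Lieb}. Its configurations are the gradients of integer-valued height functions. When all weights are equal, the case called \emph{square ice}, the height function is a uniform graph homomorphism from a piece of $\ZZ^2$ to $\ZZ$. For weights $a=b=1$ and $c\le 2$, the Coulomb gas picture predicts that this random surface behaves at large scales like a Gaussian free field (GFF).

Much of this prediction is now proved. Square ice was shown to be delocalised in \cite{CPST}, with logarithmic variance in \cite{DHLRR}, and the latter result was extended to $c\in[1,2]$ in \cite{DKMO}; see also \cite{GL,Wu}. Convergence to the GFF was obtained by Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} for $c\in[\sqrt3,2]$, and in the preprint \cite{OAI} for $c\in(0,2]$.

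These results describe typical heights. The \emph{extreme} heights are well understood for real-valued fields. For the discrete GFF, the leading order of the maximum was found in \cite{BDG}, its tightness in \cite{BZ12}, and its limit law in \cite{BDZ}. For Ginzburg--Landau fields with uniformly convex potential, the leading order is due to Belius and Wu \cite{BW}, and tightness to Schweiger, Wu and Zeitouni \cite{SWZ}.

Much less is known for rough surfaces with integer values. The maximum of the integer-valued GFF at high temperature is of order $\ln N$ \cite{Wirth}, and a limit law is available on the hierarchical lattice \cite{BH}. The range of a random homomorphism has been studied since \cite{BHM}, see also \cite{BYY}. For the six-vertex model, circuit estimates such as those of \cite{DHLRR,DKMO} locate the maximum only up to a multiplicative constant. The scaling limit does not suffice either: it concerns finitely many scales at a time, whereas the maximum is produced by rare events on all scales down to the lattice spacing.

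In this article we determine the constant, and we prove that the fluctuations of the maximum are of order one, for every $c\in[1,2]$. We know of no earlier proof of tightness for the maximum of a rough integer-valued height function on $\ZZ^2$.

Our starting point is an idea of Borot, Bouttier and Duplantier \cite{BBD}, developed for the $O(n)$ model on random planar maps. They cut a configuration along its nested loops, and give an extra weight $s$ to each loop separating a marked point from the boundary. Independent labels on the loops merely multiply $s$ by their moment generating function, and large deviations follow by a Legendre transform. We apply this to the level loops of the height function, where the label is the jump $\pm2$ of the height. There is no exact solution in our setting, so we use the substitution $s=\cosh 2\lambda$ in both directions. Over a fixed range of scales, it converts Gaussian heights into a nesting exponent. The nested structure then carries this exponent across all scales, and the same substitution converts it back into heights. Tightness comes from the nonlinear recursion given by the same decomposition.

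\subsection*{Notations}
The weight $c\in[1,2]$ is fixed, and all constants may depend on it. We set
\begin{equation}\label{eq:v}
v=\frac{1}{2\pi\arcsin(c/2)} .
\end{equation}
A random element of a partially ordered set is \emph{associated} if any two increasing functions of it are nonnegatively correlated.

\section{Definitions, reminders and main results}

\subsection{The six-vertex model in a domain}

\subsubsection{Height functions and their weights}
Heights are attached to the points of $\ZZ^2$, called \emph{sites}. A site is even or odd according to the parity of the sum of its coordinates. The even sites, joined along the diagonals of the unit squares, form a rotated square lattice $\LL$, with one odd site in each face. If $e$ is an edge of $\LL$, we write $e^*$ for the other diagonal of the same unit square.

A \emph{domain} is the bounded open set $D$ enclosed by a simple cycle $\partial D$ of $\LL$. Its \emph{inner edges} are the edges of $\LL$ in $\overline D$ which are not on $\partial D$. For an even site $x$ and an integer $n\ge1$, the \emph{box}
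\[
\Lambda_n(x)=\{y\in\mathbb R^2:\ |y-x|_1<2n\}
\]
is a domain, made of $2n\times 2n$ faces of $\LL$. We put $\Lambda_n=\Lambda_n(0)$.

A \emph{height function} on $D$ is an integer function $h$ on the sites of $\overline D$ which is even on even sites and changes by $\pm1$ between nearest neighbours. For each inner edge $e$, it is constant on at least one of $e$ and $e^*$. Its weight is
\[
w(h)=c^{\,\#\{e\text{ inner}\,:\ h\text{ is constant on }e\text{ and on }e^*\}} .
\]
We denote by $\PP_D$ the probability measure proportional to $w$ on the height functions vanishing on $\partial D$, and we set $M=\max h$. For $c=1$, this is the uniform measure.

\subsubsection{Level loops}
Given $h$, we draw a set $\omega$ of \emph{open} edges of $\LL$. The edges of $\partial D$ are open. An inner edge $e$ is closed if $h$ is not constant on $e$, and open if $h$ is not constant on $e^*$. The remaining edges are open with probability $1/c$, independently. We keep the notation $\PP_D$ for the law of $(h,\omega)$.

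The \emph{spin} of an even site is $\sigma=(-1)^{h/2}$. Let $\omega^{\pm}$ be the set of open edges whose endpoints have spin $\pm$, and $\omega^0$ the set of open edges whose endpoints have height $0$. Note that $\omega^+$ and $\omega^-$ share no vertex.

The \emph{children} of $D$ are the domains with boundary in $\omega^-$ which are maximal for inclusion. Inside a child, we subtract the boundary height from $h$ and repeat the construction. This produces the \emph{level domains}, arranged in generations, $D$ being of generation $0$. Their boundaries are the \emph{level loops}. The \emph{depth} $K(S)$ of a box $S\subset D$ is the largest generation of a level domain containing $S$.

\subsection{The rough phase}

Besides classical inequalities, we use two results from the literature. The first is the circuit estimate of Duminil-Copin, Karrila, Manolescu and Oulamara.

\begin{theorem}[\cite{DKMO}]\label{th:rsw}
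For $k,\ell>0$ there is $p>0$ such that the following holds for all large $n$. Consider the six-vertex measure inside a nearest-neighbour circuit surrounding $[-2n,2n]^2$, on which heights bounded by $\ell$ in absolute value are prescribed. With probability at least $p$, some nearest-neighbour circuit of sites with $h\ge k$ surrounds $[-n,n]^2$.
\end{theorem}

As $L\to\infty$, the law of the gradient of $h$ under $\PP_{\Lambda_L}$ converges locally to the slope-zero state of the plane, which is also the limit of the balanced measures on tori; see \cite{GL,DKLM}. The second result is the scaling limit of this state. We extend $h$ to a function which is constant on the unit square centred at each site.

\begin{theorem}[\cite{DKLM} for $c\ge\sqrt3$, \cite{OAI} in general]\label{th:gff}
Let $f$ be smooth and compactly supported, with $\int f=0$. In the slope-zero state, $\int h(ny)f(y)\,\dd y$ converges in law, as $n\to\infty$, to a centred Gaussian variable of variance
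\[
-v\iint \ln|y-y'|\,f(y)f(y')\,\dd y\,\dd y' .
\]
\end{theorem}

\subsection{Main results}

Our first result holds with no assumption on the size or shape of the domain. Its proof does not use Theorem~\ref{th:gff}.

\begin{theorem}\label{th:tight}
There are $A,\alpha>0$ such that, for every domain $D$ and every $k\ge0$,
\[
\PP_D\big[\,|M-\EE_DM|\ge k\,\big]\le A\,e^{-\alpha k}.
\]
\end{theorem}

Thus the maximum has bounded variance, although the variance of a single height in the bulk diverges. The second result gives its position.

\begin{theorem}\label{th:max}
Let $D_N\subset\Lambda_N$ be domains containing a box $\Lambda_{r_N}(x_N)$ with $\ln r_N\sim\ln N$. Then
\[
\lim_{N\to\infty}\frac{\EE_{D_N}M}{\ln N}=2\sqrt v=\sqrt{\frac{2}{\pi\arcsin(c/2)}} .
\]
\end{theorem}

Some values are listed in Table~\ref{tab}. By symmetry, the range $\max h-\min h$ is also tight around its mean, which is twice that of $M$.

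\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c||c|c|c|c|}
\hline
$c$ & $1$ (square ice) & $\sqrt2$ & $\sqrt3$ & $2$\\ \hline
$v$ & $3/\pi^2$ & $2/\pi^2$ & $3/(2\pi^2)$ & $1/\pi^2$\\ \hline
$2\sqrt v$ & $2\sqrt3/\pi$ & $2\sqrt2/\pi$ & $\sqrt6/\pi$ & $2/\pi$\\ \hline
\end{tabular}
\medskip
\caption{The variance per unit of logarithmic scale, and the constant of the maximum.}\label{tab}
\end{table}

Theorem~\ref{th:max} rests on the behaviour of the refined generating function
\[
z_s(N,n)=\EE_{\Lambda_N}\big[s^{K(\Lambda_n)}\big],\qquad 1\le n\le N .
\]

\begin{theorem}\label{th:nest}
For $s\ge1$, as $N/n\to\infty$ and uniformly in $n$,
\[
z_s(N,n)=(N/n)^{\theta(s)+o(1)},\qquad \theta(s)=\frac v8\,\big(\operatorname{arccosh}s\big)^2 .
\]
Consequently, for every $\lambda\in\mathbb R$ and $a>0$,
\[
\EE_{\Lambda_N}\big[e^{\lambda h(0)}\big]=N^{v\lambda^2/2+o(1)},\qquad
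\PP_{\Lambda_N}\big[h(0)\ge a\ln N\big]=N^{-a^2/(2v)+o(1)} .
\]
\end{theorem}

\begin{remark}
Theorems~\ref{th:tight} and~\ref{th:max} also hold in the square $[-N,N]^2$ with boundary heights alternating between $0$ and $1$. Indeed, let $D$ be the domain formed by the faces of the odd sites of the square. Under $\PP_D$, the boundary heights of the square lie between the alternating ones and their shift by $-2$. By Lemma~\ref{lem:fkg}(i) and Holley's inequality, the two maxima are within $2$ of each other in stochastic order.
\end{remark}

By analogy with the GFF, the next term of $\EE_{\Lambda_N}M$ should be $-\frac34\sqrt v\,\ln\ln N$. We do not prove this, as we have no rate of convergence in Theorem~\ref{th:gff}. Nor do we treat $c<1$, where our correlation inequalities are not available.

\subsection{Relation with other works}

The percolation $\omega$ and its positive association come from \cite{GP,Lis,GL}, and a similar construction for Lipschitz functions is in \cite{GM}. A tree of level loops is used in \cite{DKLM}. Association of $|h|$ goes back to \cite{BHM,DHLRR,DKMO}. We reprove the versions we need in Appendix~\ref{app}.

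The decomposition along outermost loops used in \cite{BBD} originates in \cite{BBG}. Independent labels on loops were introduced by Miller, Watson and Wilson \cite{MWW}, who related them to the extremes of the GFF. In Section~\ref{sec:tight}, we propagate a lower bound on the steepness of a tail through a recursion. This idea is due to Bramson and Zeitouni \cite{BZ09}, who applied it to branching random walks. The new difficulty is that our particles are random domains of arbitrary shape, for which branching must be established uniformly. The log-concavity used there is in the spirit of \cite{Sheffield}.

\subsection{Comparison with CLE}

The following check is not used in the proofs. At $c=2$, the height is a sum of independent signs over the loops of the random-cluster model with $q=4$, whose scaling limit is the conformal loop ensemble $\mathrm{CLE}_4$ \cite{ADHLM}. The decrement $T$ of the log-conformal radius from one loop to the next satisfies $\EE[e^{-\theta T}]=1/\cosh(\pi\sqrt{2\theta})$ \cite{SSW}. With a weight $\cosh\lambda$ per loop, the growth exponent solves $\cosh\lambda\cdot\EE[e^{-\theta T}]=1$. This gives $\theta=\lambda^2/(2\pi^2)$, which is $v\lambda^2/2$ for $c=2$.

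\section{First results on level loops}

\subsection{Markov property and correlation inequalities}

The weight of a pair $(h,\omega)$ is a product over inner edges. An open edge $e$ requires $h$ to be constant on $e$, and contributes $1$. A closed edge requires $h$ to be constant on $e^*$; it contributes $c-1$ if $h$ is also constant on $e$, and $1$ otherwise. The factor of an open edge does not involve the odd sites, whence the Markov property:

\begin{itemize}
\item[(M)] Let $D_1,\dots,D_m\subset D$ be disjoint domains. Given that their boundaries are open, and given $(h,\omega)$ outside them, the pairs $(h-h|_{\partial D_i},\omega)$ inside them are independent, with laws $\PP_{D_i}$.
\end{itemize}

We order the configurations $(\sigma,\omega)$ by saying that they increase when $\sigma$ increases, $\omega^+$ grows and $\omega^-$ shrinks.

\begin{lemma}\label{lem:fkg}
\begin{itemize}
\item[(i)] Any two height functions on $D$ satisfy $w(h\vee h')\,w(h\wedge h')\ge w(h)\,w(h')$. In particular, $h$ is associated under $\PP_D$.
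\item[(ii)] The pair $(-|h|,\omega^0)$ is associated under $\PP_D$.
\item[(iii)] The pair $(\sigma,\omega)$ is associated under $\PP_D$. It remains so conditionally on the states of any set of edges together with the spins of their endpoints.
\end{itemize}
\end{lemma}

The proof is in Appendix~\ref{app}.

\subsection{The nesting tree}

\begin{lemma}\label{lem:children}
The children $D_i$ of $D$ are disjoint. The height is $\pm2$ on each $\partial D_i$, and $|h|\le2$ outside the children. Given the children and $(h,\omega)$ outside them, the pairs $(h-h|_{\partial D_i},\omega)$ inside them are independent, with laws $\PP_{D_i}$.
\end{lemma}

\begin{proof}
If two domains with boundaries in $\omega^-$ overlap, the outer boundary of their union is a cycle of $\omega^-$. Hence children are disjoint. A family of disjoint domains with boundaries in $\omega^-$ is the family of children exactly when every cycle of $\omega^-$ using no inner edge of a member is the boundary of a member. This condition depends only on the outside of the family, so (M) gives the last claim.

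Suppose $h(x)\ge3$. Among the odd sites with $h\ge3$, take the diagonally connected component which contains $x$ if $x$ is odd, or the four neighbours of $x$ if $x$ is even. None of its sites is adjacent to $\partial D$. The outer boundary of the union of the corresponding faces is a cycle of $\LL$ surrounding $x$. Each edge of this cycle separates a height $3$ from a height $1$, so it is open and at height $2$. Thus $x$ lies in a child, and the same holds if $h(x)\le-3$. A site of $\partial D_i$ lies in no child and has spin $-$, so its height is $\pm2$.
\end{proof}

Let $\mathcal F_k$ be the $\sigma$-field generated by the level domains of generations up to $k$, and by $(h,\omega)$ outside those of generation $k$. By iteration, given $\mathcal F_k$, the level domains of generation $k$ carry independent zero-boundary samples, shifted by their boundary heights. The same holds at stopping times of this filtration.

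\subsection{Separating loops and their weights}

For a box $S\subset D$, let $H(S)$ be the boundary height of the last level domain containing $S$. We abbreviate $K_r=K(\Lambda_r)$ and $H_r=H(\Lambda_r)$. A domain contains an even site $x$ if and only if it contains $\Lambda_1(x)$. So Lemma~\ref{lem:children} gives
\begin{equation}\label{eq:point}
|h(x)-H(\Lambda_1(x))|\le2\qquad\text{for even }x\in D .
\end{equation}

\begin{proposition}\label{prop:weight}
Conditionally on the sequence of level domains containing $S$, their boundary heights form a simple random walk with steps $\pm2$. In particular,
\begin{equation}\label{eq:weight}
\EE_D\big[e^{\lambda H(S)}\big]=\EE_D\big[(\cosh2\lambda)^{K(S)}\big].
\end{equation}
\end{proposition}

\begin{proof}
The map $h\mapsto-h$ preserves $\PP_D$ and leaves $(\sigma,\omega)$ unchanged. So the boundary height of the child containing $S$ is uniform on $\{\pm2\}$, given that child. By Lemma~\ref{lem:children}, the law of the later domains and increments depends only on the child. We conclude by induction.
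\end{proof}

\subsection{Monotonicity in the domain}

Set $u_D(t)=\PP_D[M\ge t]$.

\begin{lemma}\label{lem:mono}
\begin{itemize}
\item[(i)] If $S\subset D'\subset D$, then $K(S)$ is stochastically smaller under $\PP_{D'}$ than under $\PP_D$.
\item[(ii)] If $D_1,\dots,D_m\subset D$ are disjoint domains, then
\[
\PP_D[\max|h|<t]\le\prod_i\PP_{D_i}[\max|h|<t].
\]
\item[(iii)] If moreover $u_D(t)\le\frac14$, then $\sum_iu_{D_i}(t)\le u_D(t)+2u_D(t)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The law of $(\sigma,\omega)$ under $\PP_{D'}$ is obtained from $\PP_D$ by conditioning on the increasing event $\partial D'\subset\omega^+$. By Lemma~\ref{lem:fkg}(iii) and Strassen's theorem, the two samples can be coupled so that the set $\omega^-$ of $D'$ is included in that of $D$. Every child of $D'$ then lies in a child of $D$. With Lemma~\ref{lem:children}, the inequality between the probabilities of $K(S)\ge k$ follows by induction on $k$.

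(ii) By Lemma~\ref{lem:fkg}(ii), conditioning on $\bigcup_i\partial D_i\subset\omega^0$ increases the probability that $\max|h|<t$. Then apply (M).

(iii) By Lemma~\ref{lem:fkg}(i), the events $\max h<t$ and $\min h>-t$ are negatively correlated. Together with (ii) and symmetry, this gives
\[
1-2u_D(t)\le\PP_D[\max|h|<t]\le\prod_i\big(1-u_{D_i}(t)\big)^2\le \exp\Big(-2\sum_iu_{D_i}(t)\Big).
\]
It remains to use $-\ln(1-y)\le y+y^2$ for $0\le y\le\frac12$.
\end{proof}

\subsection{Confinement of level loops}

Let $\mathcal B(x,r,r')$ be the event that no path of $\omega^-$ joins $\Lambda_r(x)$ to the complement of $\Lambda_{r'}(x)$. It is increasing.

\begin{lemma}\label{lem:cycles}
There is $p_0>0$ such that the following holds for all even $x$ and all integers $r,j\ge1$.
\begin{itemize}
\item[(i)] Let $D\supset\Lambda_{6^jr}(x)$, and fix a sign. With $\PP_D$-probability at least $1-(1-p_0)^j$, there is a cycle of $\omega^\pm$ in $\Lambda_{6^jr}(x)$ surrounding $\Lambda_r(x)$.
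\item[(ii)] For independent samples in any finite family of disjoint domains, $\mathcal B(x,r,6^jr)$ has probability at least $1-(1-p_0)^j$.
\end{itemize}
\end{lemma}

\begin{proof}
We may take $x=0$. Under $\PP_{\Lambda_{5r}}$, we have $|h|\le1$ on the staircase circuit running along the boundary. Condition on these heights and apply Theorem~\ref{th:rsw} with $n=2r$. For large $r$, with probability bounded below, a circuit with $h\ge3$ surrounds $\Lambda_r$. By Lemma~\ref{lem:children} it lies in a child, so a cycle of $\omega^-$ surrounds $\Lambda_r$. This last event has positive probability for every $r$. Hence it has probability at least some $p_0>0$ for all $r$.

Now let $D\supset\Lambda_{6r}$. Condition on the edges which are not inner to $\Lambda_{6r}$ and on the spins of their endpoints. The increasing event $\partial\Lambda_{5r}\subset\omega^+$ still has positive probability, as one sees on \eqref{eq:spin}. By Lemma~\ref{lem:fkg}(iii), conditioning further on it can only lower the probability of a cycle of $\omega^-$ in $\Lambda_{5r}$ surrounding $\Lambda_r$. By (M), this probability was therefore at least $p_0$. The same argument applies with the signs exchanged. Examining $j$ successive annuli from the outside proves (i).

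For (ii), take a large $D$ containing the family. The independent samples of $(\sigma,\omega)$ are obtained by conditioning $\PP_D$ on an increasing event: all edges which are not inner to a member belong to $\omega^+$. A cycle of $\omega^+$ as in (i) implies $\mathcal B(0,r,6^jr)$, so Lemma~\ref{lem:fkg}(iii) concludes.
\end{proof}

Given an integer $C$, let $T_r$ be the least $j\ge1$ such that every level domain of generation $K_r+j$ meeting $\Lambda_r$ is contained in $\Lambda_{Cr}$. Both $K_r+1$ and $K_r+T_r$ are stopping times.

\begin{lemma}\label{lem:conf}
\begin{itemize}
\item[(i)] For every $\beta>0$, one can choose $C$ so that, for all $r$, all $D\supset\Lambda_r$ and all $j\ge2$,
\[
\PP_D\big[T_r\ge j\,\big|\,\mathcal F_{K_r+1}\big]\le\beta^{j-2}.
\]
\item[(ii)] There is an integer $C_0$ such that, if $D\supset\Lambda_{C_0r}$, then with probability at least $\frac12$ some level domain contains $\Lambda_r$ and is contained in $\Lambda_{C_0r}$.
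\end{itemize}
\end{lemma}

\begin{proof}
(i) From generation $K_r+1$ on, no level domain contains $\Lambda_r$. If one of them meets $\Lambda_r$, so does its boundary. Apply Lemma~\ref{lem:cycles}(ii) to the level domains of such a generation. For $C$ large, with conditional probability at least $1-\beta$, all their children meeting $\Lambda_r$ lie in $\Lambda_{Cr}$. The event $T_r\ge j$ requires $j-2$ successive failures.

(ii) Choose $j$ with $(1-p_0)^j\le\frac14$, and put $C_0=6^{2j}$. With probability at least $\frac12$, there is a cycle $\gamma^+$ of $\omega^+$ in $\Lambda_{C_0r}$, surrounding a cycle $\gamma^-$ of $\omega^-$, which surrounds $\Lambda_r$. Let $D'$ be the last level domain containing the interior of $\gamma^+$. Its boundary has spin $+$, since otherwise the interior of $\gamma^+$ would lie in a child. So the interior of $\gamma^-$ lies in a child $D''$ of $D'$. The boundary of $D''$ avoids $\gamma^+$ and does not surround it. Hence $D''$ is inside $\gamma^+$.
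\end{proof}

\section{Depth of a box and large deviations of the height}

In this section, $s=\cosh2\lambda\ge1$, so that $\theta(s)=v\lambda^2/2$. By Lemma~\ref{lem:mono}(i), $z_s(N,n)$ is nondecreasing in $N$.

\subsection{Multiplicativity over scales}

\begin{lemma}\label{lem:mult}
There is an integer $C=C(s)$ such that, for $m\le n\le N$,
\begin{equation}\label{eq:sub}
\EE_{\Lambda_N}\big[s^{K_m-K_n}\,\big|\,\mathcal F_{K_n+1}\big]\le3s^2\,z_s(Cn,m).
\end{equation}
In particular, $z_s(N,m)\le3s^2\,z_s(N,n)\,z_s(Cn,m)$. Moreover, for $1\le s'<s$,
\begin{equation}\label{eq:super}
z_s(N,m)\ge(1-s'/s)\,z_{s'}(N,n)\,z_s(n,m).
\end{equation}
\end{lemma}

\begin{proof}
Take $\beta=1/(2s)$ in Lemma~\ref{lem:conf}(i). The conditional expectation of $s^{T_n}$ is then at most $s+2s^2\le3s^2$. If a level domain of generation $K_n+T_n$ contains $\Lambda_m$, it lies in $\Lambda_{Cn}$. By Lemma~\ref{lem:mono}(i), the later generations contribute a factor at most $z_s(Cn,m)$. This proves \eqref{eq:sub}.

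The event $K_n\ge k$ belongs to $\mathcal F_k$, and on it a level domain of generation $k$ contains $\Lambda_n$. Hence
\[
z_s(N,m)\ge s^k\,\PP_{\Lambda_N}[K_n\ge k]\,z_s(n,m).
\]
Multiplying by $(s'/s)^k$ and summing over $k\ge0$ gives \eqref{eq:super}.
\end{proof}

\subsection{Level loops versus smooth averages}

For each $n$, choose $L(n)\ge n^2$ so large that the gradient of $h$ on $\Lambda_{n^2}$, under $\PP_{\Lambda_{L(n)}}$, is within $1/n$ of the slope-zero state in total variation. Write $\mathbf P_n=\PP_{\Lambda_{L(n)}}$. Theorem~\ref{th:gff} then holds under $\mathbf P_n$.

Fix a smooth probability density $\varphi$ supported in the unit disc, and put $h_r=\int h(ry)\varphi(y)\,\dd y$. For $r\ge2$, this is an average of heights in $\Lambda_r$.

\begin{lemma}\label{lem:error}
For every $\mu>0$ there is $B_\mu$ such that, for all integers $R\ge1$ and all $t\ge0$,
\[
\limsup_{n\to\infty}\mathbf P_n\big[\,|h_{Rn}-H_{Rn}|\ge t\,\big]\le B_\mu\,e^{-\mu t}.
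\]
\end{lemma}

\begin{proof}
Let $r=Rn$, and choose $C$ in Lemma~\ref{lem:conf}(i) for $\beta=e^{-4\mu}$. Consider the level domains of generation $K_r+T_r$ which meet $\Lambda_r$. They lie in $\Lambda_{Cr}$. Let $\mathcal G$ be generated by $\mathcal F_{K_r+T_r}$ and by the whole configuration outside these domains.

At a site of $\Lambda_r$, the conditional expectation of $h$ given $\mathcal G$ is the boundary height of the domain containing the site if there is one, and $h$ itself otherwise. By Lemma~\ref{lem:children}, it is within $2T_r$ of $H_r$. Therefore
\[
|h_r-H_r|\le2T_r+|X|,\qquad X=h_r-\mathbf E_n[h_r\,|\,\mathcal G].
\]
The first term exceeds $t/2$ with probability at most $e^{8\mu}e^{-\mu t}$.

Let $h_r'$ be the average defined like $h_r$, but centred at $(4Cr,0)$. It is $\mathcal G$-measurable, so $h_r-h'_r$ is the sum of $X$ and of a $\mathcal G$-measurable variable. Given $\mathcal G$, the variable $X$ is symmetric. Hence
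\[
\mathbf P_n[\,|X|\ge t/2\,]\le2\,\mathbf P_n[\,|h_r-h_r'|\ge t/2\,].
\]
By Theorem~\ref{th:gff}, $h_r-h_r'$ converges to a centred Gaussian variable whose variance depends on $C$ but not on $R$. The claim follows.
\end{proof}

\subsection{The exponent over a fixed range of scales}

\begin{lemma}\label{lem:block}
For every $s\ge1$ and every integer $R$, $\limsup_{n}z_s(Rn,n)$ is finite. As $R\to\infty$, both this upper limit and the corresponding lower limit are $R^{\theta(s)+o(1)}$.
\end{lemma}

\begin{proof}
Under $\mathbf P_n$, set $\Delta_R=K_n-K_{Rn}$ and $S_R=H_n-H_{Rn}$. By Proposition~\ref{prop:weight}, $S_R$ is a sum of $\Delta_R$ independent steps $\pm2$. By Theorem~\ref{th:gff}, applied to $f=\varphi-R^{-2}\varphi(\cdot/R)$, the difference $h_n-h_{Rn}$ converges to a centred Gaussian variable $G_R$ of variance $v\ln R+O(1)$.

\medskip\noindent\emph{Step 1. Comparison with a box.}
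Let $\tau$ be the first generation whose level domain containing $\Lambda_n$ lies in $\Lambda_{C_0Rn}$. By Lemma~\ref{lem:conf}(ii), for large $n$, this domain exists and contains $\Lambda_{Rn}$ with probability at least $\frac12$. Also $K_{C_0Rn}\le\tau$. Lemma~\ref{lem:mono}(i) then gives
\begin{equation}\label{eq:comp}
\PP_{\Lambda_{Rn}}[K_n\ge k]\le2\,\mathbf P_n[\Delta_{C_0R}\ge k]\qquad(k\ge0).
\end{equation}
With \eqref{eq:sub}, we obtain
\begin{equation}\label{eq:two}
z_s(Rn,n)\le2\,\mathbf E_n\big[s^{\Delta_{C_0R}}\big],\qquad
\mathbf E_n\big[s^{\Delta_R}\big]\le3s^2\,z_s(CRn,n).
\end{equation}

\medskip\noindent\emph{Step 2. Uniform integrability.}
Given $\Delta_{C_0R}\ge k$, we have $S_{C_0R}\ge2k$ with probability at least $2^{-k-1}$. So the left side of \eqref{eq:comp} is at most $2^{k+2}\,\mathbf P_n[S_{C_0R}\ge2k]$. By Lemma~\ref{lem:error} and the Gaussian limit, the upper limit of this quantity as $n\to\infty$ decays faster than any exponential in $k$. We can thus fix $k$ such that $\PP_{\Lambda_{Rn}}[K_n\ge k]\le(2s)^{-k}$ for all large $n$.

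All level domains lie in $\Lambda_{Rn}$. Applying Lemma~\ref{lem:mono}(i) every $k$ generations, we get $\PP_{\Lambda_{Rn}}[K_n\ge jk]\le(2s)^{-jk}$ for all $j$. Hence $z_s(Rn,n)\le2s^k$ for large $n$, which is the first claim. As $s$ and $R$ are arbitrary, \eqref{eq:two} shows that
\[
\mathbf E_n\big[e^{\lambda S_R}\big]=\mathbf E_n\big[(\cosh 2\lambda)^{\Delta_R}\big]
\]
is bounded in $n$ for every $\lambda$. So the variables $e^{\lambda S_R}$ are uniformly integrable.

\medskip\noindent\emph{Step 3. The exponent.}
The pairs $(S_R,h_n-h_{Rn})$ are tight. Let $(S,G_R)$ be a subsequential limit in law. By Step 2, $\mathbf E_n[s^{\Delta_R}]\to\EE[e^{\lambda S}]$ along the subsequence. By Lemma~\ref{lem:error}, each exponential moment of $|S-G_R|$ is bounded independently of $R$ and of the subsequence. For $p>1$, H\"older's inequality therefore gives
\[
B^{-1}\,\EE\big[e^{\lambda G_R/p}\big]^{p}\le\EE\big[e^{\lambda S}\big]\le B\,\EE\big[e^{p\lambda G_R}\big]^{1/p},
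\]
where $B$ depends only on $p$ and $\lambda$. Letting $R\to\infty$ and then $p\to1$, we find $\EE[e^{\lambda S}]=R^{v\lambda^2/2+o(1)}$, uniformly over subsequential limits. The second claim follows from \eqref{eq:two} and monotonicity in $R$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:nest}}

Assume $s>1$ and fix $\varepsilon>0$. Let $C$ be as in Lemma~\ref{lem:mult}. For $R$ large, Lemma~\ref{lem:block} provides $n_0$ such that $z_s(CRn,n)\le(CR)^{\theta(s)+\varepsilon}$ for $n\ge n_0$. Put $m'=\max(m,n_0)$. Applying Lemma~\ref{lem:mult} with $n=R^im'$ and $N=CRn$, for $0\le i<k$, we get
\[
z_s(CR^km',m)\le\big(3s^2(CR)^{\theta(s)+\varepsilon}\big)^k\,z_s(Cm',m).
\]
The last factor is bounded uniformly in $m$, by the first claim of Lemma~\ref{lem:block}. Monotonicity in $N$ gives
\[
\limsup_{N/m\to\infty}\frac{\ln z_s(N,m)}{\ln(N/m)}\le\frac{\ln(3s^2)+(\theta(s)+\varepsilon)\ln(CR)}{\ln R}.
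\]
Similarly, fix $s'\in(1,s)$. For $R$ large and a suitable $n_0$, \eqref{eq:super} gives
\[
z_s(R^km',m)\ge\big((1-s'/s)\,R^{\theta(s')-\varepsilon}\big)^k .
\]
Letting $R\to\infty$, $\varepsilon\to0$ and $s'\to s$ proves the estimate on $z_s$.

By \eqref{eq:weight}, we then have $\EE_{\Lambda_N}[e^{\lambda H_n}]=(N/n)^{v\lambda^2/2+o(1)}$ for every real $\lambda$. We apply the G\"artner--Ellis theorem \cite{DZ} along an arbitrary sequence with $N/n\to\infty$. The Legendre transform of $v\lambda^2/2$ is $a^2/(2v)$, so for $a>0$ and uniformly in $n$,
\begin{equation}\label{eq:ldp}
\PP_{\Lambda_N}\big[H_n\ge a\ln(N/n)\big]=(N/n)^{-a^2/(2v)+o(1)} .
\end{equation}
The statements on $h(0)$ follow from the case $n=1$ and \eqref{eq:point}. \qed

\section{Fluctuations of the maximum}\label{sec:tight}

\subsection{The recursion}

Let $D_i$ be the children of $D$, and $\xi_i=\pm2$ their boundary heights. By Lemma~\ref{lem:children}, for every even $t$,
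\begin{equation}\label{eq:rec}
u_D(t)\ge1-\EE_D\Big[\prod_i\big(1-u_{D_i}(t-\xi_i)\big)\Big],\quad\text{with equality if }t\ge4 .
\end{equation}
We will deduce that the tail $u_D$ cannot be flat where it is small.

\begin{proposition}\label{prop:steep}
There is $\delta\in(0,\frac18]$ such that, for every domain $D$ and every even $t$,
\[
u_D(t-2)\ge f(u_D(t)),\qquad\text{where}\quad f(u)=u+u\,(\delta-u)_+ .
\]
\end{proposition}

\subsection{A uniform branching property}

We need to know that the children often share the probability of a high maximum, no single child keeping most of it. This will follow from a geometric statement, valid for domains of any shape.

\begin{lemma}\label{lem:branch}
There is $\eta>0$ with the following property. Let $\mathcal H$ be a nonempty collection of subdomains of $D$ such that:
\begin{itemize}
\item[(a)] no two members are disjoint;
\item[(b)] a translate of a member by an even vector is a member, provided it lies in $D$;
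\item[(c)] no member is contained in a box $\Lambda_6(x)$.
\end{itemize}
Then, with $\PP_D$-probability at least $\eta$, no child of $D$ belongs to $\mathcal H$.
\end{lemma}

\begin{proof}
Let $\rho\ge7$ be the least integer such that some box $\Lambda_\rho(x)$ contains a member $D^*$. The box $\Lambda_{3\rho}(x)$ contains two disjoint translates of $D^*$. By (a) and (b), it is not contained in $D$.

Let $r=\lfloor(\rho-1)/6\rfloor$, so that $6r<\rho\le12r$. Cover $\Lambda_{3\rho}(x)$ by at most $73^2$ boxes $\Lambda_r(y)$. By Lemmas~\ref{lem:cycles}(ii) and~\ref{lem:fkg}(iii), all the events $\mathcal B(y,r,6r)$ occur with probability at least $\eta=p_0^{73^2}$.

Suppose that they occur and that a child $D'$ belongs to $\mathcal H$. By (a), $D'$ meets $D^*$. So $D'$ meets $\Lambda_{3\rho}(x)$ without containing it, and $\partial D'$ meets one of the boxes $\Lambda_r(y)$. As $\partial D'\subset\omega^-$, this forces $D'\subset\Lambda_{6r}(y)$, which contradicts the minimality of $\rho$.
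\end{proof}

\subsection{Proof of Proposition~\ref{prop:steep}}

Put $\kappa=(1+\delta)(1+4\delta)$. Choose $\delta\le\eta/8$ so small that
\[
\kappa\le\tfrac43,\qquad \kappa^2\le1+\tfrac{\eta}{12},
\]
and that $2\delta$ is below each of the finitely many nonzero values of $u_{D'}(t')$ with $D'\subset\Lambda_6$.

We argue by induction on the area of $D$. Let $u=u_D(t)$. The inequality is trivial if $t\le2$, since then $u_D(t-2)=1$. It is also trivial if $u=0$ or $u\ge\delta$. These cases cover the domains which cannot have a child. So let $t\ge4$ and $0<u<\delta$, and suppose for a contradiction that
\begin{equation}\label{eq:flat}
u_D(t-2)<f(u)\le(1+\delta)u .
\end{equation}

By Lemma~\ref{lem:mono}(iii), any disjoint subdomains $D'_j$ of $D$ then satisfy
\begin{equation}\label{eq:sum}
\sum_ju_{D'_j}(t-2)\le\kappa u .
\end{equation}
Let $\mathcal H$ be the collection of subdomains $D'$ with $u_{D'}(t-2)>\frac23u$. It contains $D$, and it satisfies (b) by translation invariance. It satisfies (a) by \eqref{eq:sum}, since $\kappa\le\frac43$. It satisfies (c) because its members have $0<u_{D'}(t-2)\le\kappa u<2\delta$. So Lemma~\ref{lem:branch} applies.

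For the children, set $W_i=u_{D_i}(t-\xi_i)\le u_{D_i}(t-2)$. By \eqref{eq:sum}, we always have $\sum_iW_i\le\kappa u$. With probability at least $\eta$, we also have $\max_iW_i\le\frac23u$. Therefore
\begin{equation}\label{eq:square}
\EE_D\Big[\sum_iW_i^2\Big]\le\kappa u\,\Big(\kappa-\frac\eta3\Big)u\le\Big(1-\frac\eta4\Big)u^2 .
\end{equation}
On the other hand, the equality in \eqref{eq:rec} gives $\EE_D[\sum_iW_i]\ge u$.

Children are strictly smaller than $D$, so $u_{D_i}(t-2-\xi_i)\ge f(W_i)$ by induction. We use \eqref{eq:rec} at $t-2$ and at $t$, and telescope the difference of the two products. Since $W_i\le f(W_i)$ and $\sum_if(W_i)\le(1+\delta)\kappa u\le2u$, we obtain
\begin{align*}
u_D(t-2)-u&\ge\EE_D\Big[\prod_i(1-W_i)-\prod_i\big(1-f(W_i)\big)\Big]\\
&\ge(1-2u)\,\EE_D\Big[\sum_i\big(f(W_i)-W_i\big)\Big].
\end{align*}
Now $f(W)-W\ge\delta W-W^2$. With \eqref{eq:square} and $2\delta\le\eta/4$, this gives
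\[
u_D(t-2)-u\ge(1-2u)\Big(\delta u-\Big(1-\frac\eta4\Big)u^2\Big)\ge\delta u-u^2=f(u)-u .
\]
This contradicts \eqref{eq:flat}. \qed

\subsection{Proof of Theorem~\ref{th:tight}}

Let $t_0$ be the least even integer with $u_D(t_0)\le\delta/2$. For even $t\ge t_0$, Proposition~\ref{prop:steep} gives $u_D(t-2)\ge(1+\delta/2)\,u_D(t)$. Hence
\begin{equation}\label{eq:right}
\PP_D[M\ge t_0+2k]\le(1+\delta/2)^{-k}\qquad(k\ge0).
\end{equation}
Since $u_D(t_0-2)>\delta/2$, the same inequality at $t_0$ gives $u_D(t_0-2)-u_D(t_0)\ge\delta^2/5$. Thus $F(t)=\PP_D[M<t]$ satisfies
\begin{equation}\label{eq:drop}
F(t_0-2)\le(1-\delta^2/5)\,F(t_0).
\end{equation}

We next show that $F$ is log-concave on the even integers. Let $\mathcal A(m,t)$ be the set of height functions on $D$ which equal $m$ on $\partial D$ and have maximum less than $t$. Its total weight is proportional to $F(t-m)$. If $h\in\mathcal A(0,t-2)$ and $h'\in\mathcal A(-2,t)$, then
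\[
h\vee h'\in\mathcal A(0,t),\qquad h\wedge h'\in\mathcal A(-2,t-2).
\]
By Lemma~\ref{lem:fkg}(i) and the four functions theorem \cite{AD}, $F(t-2)F(t+2)\le F(t)^2$. So \eqref{eq:drop} propagates to the left:
\begin{equation}\label{eq:left}
\PP_D[M<t_0-2k]\le(1-\delta^2/5)^k\qquad(k\ge0).
\end{equation}
The bounds \eqref{eq:right} and \eqref{eq:left} do not depend on $D$. They imply that $|\EE_DM-t_0|$ is bounded, and the theorem follows. \qed

\section{Position of the maximum}

\subsection{Proof of Theorem~\ref{th:max}: upper bound}

For each even site $x\in D_N$, we have $D_N\subset\Lambda_{2N}(x)$. Let $\lambda>0$ and $s=\cosh2\lambda$. By \eqref{eq:point}, \eqref{eq:weight} and Lemma~\ref{lem:mono}(i),
\[
\EE_{D_N}\big[e^{\lambda h(x)}\big]\le e^{2\lambda}z_s(2N,1).
\]
There are $O(N^2)$ even sites, and every odd site is adjacent to one of them. By Jensen's inequality and Theorem~\ref{th:nest},
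\[
e^{\lambda\EE_{D_N}M}\le\EE_{D_N}\big[e^{\lambda M}\big]\le N^{2+v\lambda^2/2+o(1)} .
\]
The choice $\lambda=2/\sqrt v$ gives $\limsup\EE_{D_N}M/\ln N\le2\sqrt v$.

\subsection{Proof of Theorem~\ref{th:max}: lower bound}

Fix $0<a<2\sqrt v$. For an integer $R$, let $b$ be the least even integer with $b\ge a\ln R$, and put $p=R^{-2}$. Since $a^2/(2v)<2$, \eqref{eq:ldp} shows that, for every large $R$,
\[
\PP_{\Lambda_{Rn}}[H_n\ge b]\ge8p\qquad\text{for all }n\ge1 .
\]
We claim that, for all $n\ge1$ and $t\ge0$,
\begin{equation}\label{eq:step}
\PP_{\Lambda_n}[\max|h|\ge t]\ge p\quad\Longrightarrow\quad\PP_{\Lambda_{2Rn}}[\max|h|\ge t+b]\ge p .
\end{equation}

We work under $\PP_{\Lambda_{2Rn}}$, and tile $\Lambda_{Rn}$ by $R^2$ boxes $\Lambda_n(y)$. Let $J$ be the number of these boxes which lie in a level domain of boundary height $b$. By Proposition~\ref{prop:weight}, a box is counted when a simple random walk reaches $b$ within $K(\Lambda_n(y))$ steps. Since $\Lambda_{Rn}(y)\subset\Lambda_{2Rn}$, Lemma~\ref{lem:mono}(i) shows that this has probability at least $8p$. Hence $\EE[J]\ge8$.

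Explore the level domains generation by generation, without entering those of boundary height $b$. The unexplored domains are disjoint and carry independent samples. Suppose one of them contains $j$ of the boxes. By symmetry and Lemma~\ref{lem:mono}(ii), it contains a height at least $b+t$ with probability at least
\[
\tfrac12\big(1-(1-p)^j\big)\ge pj/4,
\]
where we used $pj\le1$. So $M\ge b+t$ has conditional probability at least $1-e^{-pJ/4}\ge pJ/8$. Taking expectations proves \eqref{eq:step}.

Start from $n=1$ and $t=0$, and apply \eqref{eq:step} $k=\lfloor\ln r_N/\ln(2R)\rfloor$ times. By Lemma~\ref{lem:mono}(ii) and symmetry, $\PP_{D_N}[M\ge kb]\ge p/2$. Theorem~\ref{th:tight} then gives $\EE_{D_N}M\ge kb-O(1)$, with a constant depending on $R$ but not on $N$. Therefore
\[
\liminf_{N\to\infty}\frac{\EE_{D_N}M}{\ln N}\ge\frac{a\ln R}{\ln(2R)} .
\]
We conclude by letting $R\to\infty$ and then $a\to2\sqrt v$. \qed

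\appendix

\section{Correlation inequalities}\label{app}

We prove Lemma~\ref{lem:fkg}. The FKG theorem and the standard properties of random-cluster measures can be found in \cite{Grimmett}.

\subsection{The height}

Write $|\nabla_eh|$ for the absolute difference of $h$ along a diagonal $e$. The indicator that $h$ is constant on both $e$ and $e^*$ equals $1-\frac12|\nabla_eh|-\frac12|\nabla_{e^*}h|$. On each diagonal,
\[
|\nabla(h\vee h')|+|\nabla(h\wedge h')|\le|\nabla h|+|\nabla h'| .
\]
Since $c\ge1$, this proves the lattice condition in (i). Association follows by the FKG theorem.

\subsection{An Ising partition function}

Consider a finite graph with vertex set $V$, and let $k(\omega)$ be the number of components of $(V,\omega)$. For a set $E$ of edges, put
\[
Z(E)=\sum_{\omega\subset E}2^{k(\omega)+|\omega|}(c-1)^{|E\setminus\omega|}=\sum_{\tau\in\{\pm1\}^V}\ \prod_{xy\in E}(c+\tau_x\tau_y).
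\]
The terms of the first sum define the random-cluster measure $\phi_E$ with $q=2$ and edge parameter $2/(c+1)$. It is associated, and stochastically increasing in $E$.

Adding an edge $xy$ multiplies $Z(E)$ by $c+\langle\tau_x\tau_y\rangle_E$. By Griffiths' inequalities, this factor is at least $c$, and is nondecreasing in $E$. Hence both $Z(E)$ and $c^{-|E|}Z(E)$ are nondecreasing and log-supermodular in $E$.

We also use a standard consequence of the conditional covariance formula. Suppose that $X$ is associated, and that the conditional law of $Y$ is associated and stochastically increasing in $X$. Then $(X,Y)$ is associated.

Below, the graph is the part of $\LL$ in $\overline D$, with $\partial D$ contracted to one vertex. By Euler's formula, a set $\omega$ of inner edges cuts $D$ into $k(\omega)+|\omega|+\mathrm{const}$ regions.

\subsection{The absolute value}

Let $g=|h|$, and let $E_0(g)$ be the set of inner edges on which $g$ vanishes. Given $(g,\omega^0)$, the function $h$ is specified by one free sign in each region cut out by $\omega^0$. Summing over the states of the edges outside $E_0(g)$, we find that $(g,\omega^0)$ has weight proportional to
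\[
w(g)\,c^{-|E_0(g)|}\;2^{k(\omega^0)+|\omega^0|}(c-1)^{|E_0(g)\setminus\omega^0|},\qquad\omega^0\subset E_0(g).
\]
So $g$ has weight $w(g)\,c^{-|E_0(g)|}Z(E_0(g))$. This satisfies the lattice condition, by (i) and because
\[
E_0(g\vee g')=E_0(g)\cap E_0(g'),\qquad E_0(g\wedge g')\supset E_0(g)\cup E_0(g').
\]
Given $g$, the law of $\omega^0$ is $\phi_{E_0(g)}$, which increases with $-g$. This proves (ii).

\subsection{The spins}

Let $E(\sigma)$ be the set of inner edges whose endpoints have equal spins. Since $D$ is simply connected, height functions correspond bijectively to their reductions modulo $4$, subject to constancy on $e$ or on $e^*$ for each inner edge. Given $(\sigma,\omega)$, the odd heights modulo $4$ take one of two values, chosen freely in each region cut out by $\omega$. So $(\sigma,\omega)$ has weight proportional to
\begin{equation}\label{eq:spin}
2^{k(\omega)+|\omega|}(c-1)^{|E(\sigma)\setminus\omega|},\qquad\omega\subset E(\sigma),
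\end{equation}
with the boundary spin fixed to $+$. A conditioning as in (iii) contracts or deletes some edges and fixes some spins. It thus suffices to treat \eqref{eq:spin} on an arbitrary finite graph with some spins fixed.

Let $U=\{\sigma=+\}$, and let $E[U]$ be the set of edges with both ends in $U$. The weight of $\sigma$ is proportional to $Z(E[U])\,Z(E[V\setminus U])$. Each factor satisfies the lattice condition, because
\[
E[U\cap U']=E[U]\cap E[U'],\qquad E[U\cup U']\supset E[U]\cup E[U'] .
\]
Fixing spins restricts the measure to a sublattice, so $\sigma$ is associated. Given $\sigma$, the sets $\omega^+$ and $\omega^-$ are independent, with laws $\phi_{E[U]}$ and $\phi_{E[V\setminus U]}$. The first increases with $\sigma$ and the second decreases. This proves (iii). \qed

\end{document}
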